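\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}

\title[On the interior of generic self-similar sets]{On the interior of generic self-similar sets in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $m\geq 2$, we consider systems of $m$ contracting similarities of
the plane with similarity dimension greater than two. We show that for
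an open and dense set of such systems the attractor is the closure of
its interior. The threshold is sharp, no further bound is placed on
the contraction ratios, and systems of only two maps are included. We
obtain the same conclusion in every dimension for pairs of affine maps
with commuting linear parts whose absolute determinants sum to more
than one.
\end{abstract}

\maketitle

\section{Introduction}

A finite family of contracting similarities $f_i$ of the plane
determines a unique non-empty compact set $K$ with
\[
K=\bigcup_i f_i(K).
\]
Its similarity dimension is the number $s$ for which the $s$-th powers
of the contraction ratios sum to one. If $s<2$ then $K$ has zero area.
If $s=2$ then, by a theorem of Schief \cite{schief}, $K$ has interior
points exactly when the open set condition holds. When $s>2$ the pieces
of $K$ are forced to overlap, and it is natural to expect that $K$ has
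interior points unless the parameters are special.

The corresponding statement about area is known. Jordan, Pollicott and
Simon \cite{jps} considered affine maps $A_ix+t_i$ of $\R^d$ with
$\|A_i\|<1/2$ and
\begin{equation}\label{eq:super}
\sum_i|\det A_i|>1,
\end{equation}
and proved that the attractor has positive measure for almost all
translations. For planar similarities \eqref{eq:super} says that $s>2$.
Solomyak and \'Spiewak \cite{solomyakspiewak} proved that the attractor
of the maps $z\mapsto r_iz+t_i$ of $\C$, with distinct $t_i$, has
positive area for almost all ratios with $s>2$. However, positive
measure does not imply interior. This was shown by Cs\"ornyei, Jordan,
Pollicott, Preiss and Solomyak \cite{cjpps}, in answer to a question of
Peres and Solomyak \cite{peressolomyak}. Further examples have recently
been given by Jiang and Xi \cite{jiangxi}.

The general results on interior points require more than
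\eqref{eq:super}. Feng and Feng \cite{fengfeng} showed that if
$\|A_i\|<1/2$, the $A_i$ are conformal or commute, and
$\sum_i|\det A_i|^2>1$, then the attractor has interior points for
almost all translations. For planar similarities this requires $s>4$
and at least seventeen maps. They conjectured that the exponent two can
be removed. Even the conjectured statement says nothing about systems
of at most $2^d$ maps, because of the bound on the norms. Indeed, for
two maps $r_0z+t_0$ and $r_1z+t_1$ with distinct fixed points, a change
of the translations only replaces $K$ by a similar copy.

Systems of two maps have mostly been studied when the linear parts are
equal. Hare and Sidorov \cite{haresidorov} proved that the attractor of
$Ax\pm u$, with $u$ a cyclic vector, has interior points if
$|\det A|\geq 2^{-1/d}$. For planar similarities this is the condition
$s\geq4$. Shmerkin \cite{shmerkinaffine} obtained interior points for
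almost every diagonal $2\times2$ matrix $A$ in a certain open region.
In another direction, Moreira and Yoccoz \cite{moreirayoccoz} produced
stable intervals in differences of Cantor sets at the sharp dimension
threshold, and Takahashi \cite{takahashi1,takahashi2} obtained related
results for self-similar subsets of the line. These works use
perturbations with more freedom than the original family of affine maps
provides.

We shall show that $s>2$ suffices for an open and dense set of systems
of planar similarities, with any fixed number of maps. The interior
points are found at algebraic parameters. We approximate a given system
by one defined over a number field, in such a way that a certain
product of the ratios is a unit, and the inverses of some of the Galois
conjugate maps lie close to an explicit model. A covering property of
the model then forces the original attractor to contain a disc, and
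this disc persists under perturbation. Our notion of genericity is
topological. We do not prove that the exceptional set has measure zero,
and our perturbations do not preserve equality of the linear parts.

\section{Notation and Statement of Results}

Fix $m\geq2$ and let $\D=\{0,\ldots,m-1\}$. Given maps $(f_i)_{i\in\D}$
and a word $w=w_1\ldots w_k$ we write
$f_w=f_{w_1}\circ\cdots\circ f_{w_k}$. The length of $w$ is $|w|$, its
initial segment of length $j$ is $w|j$, and $\tau(w)\in\Z^m$ is the
vector which counts the occurrences of each letter in $w$. The
Euclidean norm on $\R^m$ is also denoted by $|\cdot|$, and
$H(p)=-\sum_ip_i\log p_i$ is the entropy of a probability vector $p$.

We shall use a version of a standard condition from the theory of
blenders (see \cite{bcp}).

\begin{defn}
A system $(f_i)_{i\in\D}$ of contracting homeomorphisms of $\R^d$ has
the \emph{covering property} if there are a non-empty compact set $C$
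and a finite set $\mathcal W$ of non-empty words such that
$C\subset\bigcup_{w\in\mathcal W}f_w(\interior C)$.
\end{defn}

In this situation $\max_{x\in C}\dist(x,K)$ is at most a fixed fraction
of itself, so $C$ is contained in the attractor $K$. The sets
$f_w(\interior C)$ accumulate at every point of $K$, so $K$ is the
closure of its interior. By compactness, the same $C$ and $\mathcal W$
serve for every system whose inverse maps are uniformly close to the
$f_i^{-1}$ on a large ball. In particular the covering property is an
open condition.

\begin{theorem}\label{thm:plane}
Let $m\geq2$. In the space of all $m$-tuples of contracting
similarities of the plane with similarity dimension greater than two,
there is an open and dense set on which the following hold.
\begin{enumerate}
\item The system has the covering property.
\item The attractor is the closure of its interior.
\item There is a disc which is contained in the attractor of every
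  sufficiently close system.
\end{enumerate}
\end{theorem}

Thus, outside a nowhere dense set of parameters, a planar self-similar
set either has zero area or contains a disc, and the similarity
dimension decides which.

The orientation preserving case of Theorem \ref{thm:plane} is part of a
result which holds in every dimension. Let $\A=\R^a\times\C^b$, where
$a+b\geq1$, with coordinatewise multiplication. In any algebra of this
form we write $\|x\|$ for the largest modulus of a coordinate of $x$,
and $N(x)$ for the absolute value of the real determinant of
multiplication by $x$. The group of invertible elements is $\A^\times$.

\begin{theorem}\label{thm:algebra}
Let $m\geq2$. The system $(x\mapsto r_ix+t_i)_{i\in\D}$ has the covering
property for an open and dense set of parameters in
\[
\Bigl\{\,(r,t)\in(\A^\times)^m\times\A^m:\ \max_i\|r_i\|<1,\
\sum_iN(r_i)>1\,\Bigr\}.
\]
\end{theorem}

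\begin{corollary}\label{cor:pairs}
Let $d\geq1$, and consider the pairs of invertible affine contractions
$A_0x+t_0$, $A_1x+t_1$ of $\R^d$ such that $A_0A_1=A_1A_0$ and
$|\det A_0|+|\det A_1|>1$. A relatively open and dense set of these
pairs has the covering property.
\end{corollary}

By the remarks above, only the density of the covering property needs
proof. Section \ref{sec:model} constructs the model system, and Section
\ref{sec:galois} gives an arithmetic criterion for the covering
property. The two are combined in Section \ref{sec:algebra} to prove
Theorem \ref{thm:algebra}. In Section \ref{sec:reflections} we complete
the proofs of Theorem \ref{thm:plane} and Corollary \ref{cor:pairs}.

\section{$\lambda$-expansions and a model system}\label{sec:model}

Our aim in this section is to find a system which covers an open set
using only words with letter frequencies close to a given vector $p$,
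and whose Jacobian is nearly as small as $e^{-H(p)}$. We are free to
choose the dimension in which it acts. We start from the following
result, which is \cite[Theorem 1.2]{shmerkin} for the digit set $\D$.

\begin{theorem}[Shmerkin]\label{thm:shmerkin}
There is a set $\mathcal E\subset(0,1)$ of Hausdorff dimension zero
with the following property. Let $\lambda\in(0,1)\setminus\mathcal E$
and let $q$ be a positive probability vector on $\D$ with
$H(q)>-\log\lambda$. If $\omega_1,\omega_2,\ldots$ are independent with
law $q$, then the law of $\sum_{k\geq1}\omega_k\lambda^{k-1}$ is
absolutely continuous.
\end{theorem}

Let $\lambda\in(1/m,1)\setminus\mathcal E$, and put
\[
h_i(x)=\lambda x+i,\qquad M=\frac{m-1}{1-\lambda},\qquad I=[0,M].
\]
Since $\lambda M>1$, we may choose $0<\gamma\leq\lambda$ with
$\lambda(M-2\gamma)>1$. Let $J=[\gamma,M-\gamma]$. Consecutive
intervals $h_i(J)$ overlap, and so
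\begin{equation}\label{eq:J}
I=\bigcup_{i\in\D}h_i(I),\qquad
J\subset[\lambda\gamma,M-\lambda\gamma]=\bigcup_{i\in\D}h_i(J).
\end{equation}

\begin{lemma}\label{lem:ae}
Let $q$ be a positive probability vector with $H(q)>-\log\lambda$. For
almost every $x\in I$ there are words $u_k\in\D^k$, defined for all
large $k$, such that $x\in h_{u_k}(J)$ and $\tau(u_k)/k\to q$.
\end{lemma}

\begin{proof}
Let $X$ be the set of sums $\sum_{k\geq1}\omega_k\lambda^{k-1}$ with
$\tau(\omega|k)/k\to q$. This set is analytic, hence measurable, and it
has positive Lebesgue measure by Theorem \ref{thm:shmerkin} and the law
of large numbers. Moreover $h_i(X)\subset X$ for each $i$. By
\eqref{eq:J}, every point of $I$ lies in arbitrarily short intervals
$h_u(I)$, and in each of these $X$ has relative measure at least
$\Leb(X)/M$. Hence $I\setminus X$ has no density points, and is a null
set.

Take $x\in X$, with a corresponding sequence $\omega$. If
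$\omega_{j+1}\neq\omega_{j+2}$, then one of these digits is at least
$1$ and one is at most $m-2$. In that case
\[
h_{\omega|j}^{-1}(x)=\sum_{k\geq1}\omega_{j+k}\lambda^{k-1}
\in[\lambda,M-\lambda]\subset J.
\]
For large $k$ let $j(k)$ be the largest such $j$ with $j\leq k$. The
digits in positions $j(k)+2,\ldots,k$ are all equal, while every letter
has a positive limiting frequency in $\omega$. Therefore
$k-j(k)=o(k)$. Using \eqref{eq:J} we extend $\omega|j(k)$, one letter
at a time, to a word $u_k$ of length $k$ with $h_{u_k}^{-1}(x)\in J$.
These words have the required frequencies.
\end{proof}

We next replace almost every point by every point. To do so we
interleave several expansions, as in the decomposition of attractors
used in \cite{haresidorov}, and then project along one direction. Let
$D\geq3$ be odd, let $\zeta=\exp(2\pi\sqrt{-1}/D)$, and put
\begin{equation}\label{eq:model}
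W=\C^{(D-1)/2},\qquad
\theta=\lambda^{1/D}(\zeta,\zeta^2,\ldots,\zeta^{(D-1)/2}),\qquad
g_i(z)=\theta z+i.
\end{equation}
Here real numbers are identified with multiples of the identity of $W$.
Note that $\theta^D=\lambda$ and $N(\theta)=\lambda^{(D-1)/D}$.

\begin{lemma}\label{lem:every}
There is a compact set $B\subset W$ with non-empty interior and with
the following property. Let $q$ be as in Lemma \ref{lem:ae}, let
$\varepsilon>0$, and let $\ell$ be a sufficiently large multiple of
$D$. Then for every $z\in B$ there is $w\in\D^\ell$ with
\[
g_w^{-1}(z)\in\interior B\qquad\text{and}\qquad
|\tau(w)/\ell-q|<\varepsilon.
\]
\end{lemma}

\begin{proof}
Define $P\colon\R^D\to W$ by $P(x)=\sum_{j=0}^{D-1}x_j\theta^j$. We
have $P(x)=0$ exactly when the real polynomial
$\sum_jx_j\lambda^{j/D}T^j$ vanishes at all $D$-th roots of unity other
than $1$. Hence the kernel of $P$ is spanned by the vector $v$ with
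\[
v_j=\lambda^{-j/D}\in[1,1/\lambda].
\]
It follows that $P$ is surjective, and therefore open. Let
$J_1=[\gamma/2,M-\gamma/2]$ and $B=P(J_1^D)$. Then
$P(J^D)\subset\interior B$.

Write $\ell=Dk$. Let $Y_k$ be the set of points of $I$ which lie in no
interval $h_u(J)$ with $u\in\D^k$ and $|\tau(u)/k-q|<\varepsilon$.
Lemma \ref{lem:ae} gives $\Leb(Y_k)\to0$, so we may assume that
$D\Leb(Y_k)<\lambda\gamma/2$.

Let $z=P(x)$ with $x\in J_1^D$. For $s\in[0,\lambda\gamma/2]$ every
coordinate of $x+sv$ belongs to $I$. For each $j$, the set of $s$ with
$x_j+sv_j\in Y_k$ has measure at most $\Leb(Y_k)$. Hence for some $s$
no coordinate of $x+sv$ lies in $Y_k$, and we can write
\[
x_j+sv_j=h_{u^{(j)}}(y_j),\qquad y_j\in J,\quad u^{(j)}\in\D^k,\quad
|\tau(u^{(j)})/k-q|<\varepsilon.
\]
Define $w\in\D^\ell$ by $w_{Dn+j+1}=u^{(j)}_{n+1}$ for $0\leq n<k$ and
$0\leq j<D$. Then $|\tau(w)/\ell-q|<\varepsilon$. Since
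$\theta^D=\lambda$,
\[
g_w(P(y))=\sum_{j=0}^{D-1}\theta^j
\Bigl(\sum_{n=0}^{k-1}u^{(j)}_{n+1}\lambda^n+\lambda^ky_j\Bigr)
=P(x+sv)=z.
\]
Thus $g_w^{-1}(z)=P(y)\in\interior B$.
\end{proof}

By varying $q$ we can keep the letter counts within a bounded distance
of a prescribed line.

\begin{prop}\label{prop:model}
Let $p$ be a positive probability vector and let $0<\chi<H(p)$. There
are a system of the form \eqref{eq:model} with $N(\theta)<e^{-\chi}$, a
compact set $B\subset W$ with non-empty interior, an integer $\ell$ and
numbers $\varepsilon,R>0$ with the following property. Suppose that
$z\in B$, that $p'$ is a probability vector with
$|p'-p|\leq\varepsilon$, and that $\delta\in\R^m$ satisfies
$\sum_i\delta_i=0$ and $|\delta|\leq R$. Then there is $w\in\D^\ell$
such that
\begin{enumerate}
\item every letter occurs in $w$,
\item the closed ball of radius $\varepsilon$ about $g_w^{-1}(z)$ lies
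  in $B$,
\item $|\delta+\tau(w)-\ell p'|\leq R$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\lambda\notin\mathcal E$ with $\chi<-\log\lambda<H(p)$. Then
$\lambda>1/m$. Choose an odd $D$ so large that
$\lambda^{(D-1)/D}<e^{-\chi}$. Let $\mathbf e_i$ be the standard basis
vectors of $\R^m$, and choose $\eta\in(0,1/2)$ so small that each of
\[
q^{(i)}=(1-\eta)p+\eta\mathbf e_i
\]
has entropy greater than $-\log\lambda$. Put $p_*=\min_ip_i$ and
$\varepsilon_1=\eta p_*/(3\sqrt m)$. By Lemma \ref{lem:every} there are
$B$ and $\ell$ such that for every $z\in B$ and $i\in\D$ some
$w\in\D^\ell$ satisfies
\begin{equation}\label{eq:choice}
g_w^{-1}(z)\in\interior B,\qquad|\tau(w)/\ell-q^{(i)}|<\varepsilon_1.
\end{equation}
Such a word satisfies (1), because the entries of $q^{(i)}$ exceed
$p_*/2>\varepsilon_1$. Since $B$ is compact, there is
$\varepsilon\in(0,\varepsilon_1]$ such that $w$ can always be chosen to
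satisfy (2) as well.

Given $\delta$, we take $i$ such that $\delta_i$ is minimal. The
entries of $\delta$ sum to zero, so
$\max_j\delta_j-\delta_i\geq|\delta|/\sqrt m$. Hence
\[
\langle\delta,q^{(i)}-p\rangle
=-\eta\sum_jp_j(\delta_j-\delta_i)\leq-3\varepsilon_1|\delta|.
\]
With $w$ as in \eqref{eq:choice}, the vector $v=\tau(w)-\ell p'$
therefore satisfies $\langle\delta,v\rangle\leq-\varepsilon_1\ell|\delta|$
and $|v|\leq2\ell$. Consequently
\[
|\delta+v|^2\leq|\delta|^2-2\varepsilon_1\ell|\delta|+4\ell^2.
\]
If $|\delta|\geq2\ell/\varepsilon_1$ this gives
$|\delta+v|\leq|\delta|$. Otherwise
$|\delta+v|\leq2\ell/\varepsilon_1+2\ell$. Thus (3) holds with
$R=2\ell/\varepsilon_1+2\ell$.
\end{proof}

\section{Galois conjugates and interior points}\label{sec:galois}

Let $F$ be a number field. The algebra $F_\R=F\otimes_\Q\R$ is a
product of copies of $\R$ and $\C$, one for each archimedean place. We
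regard $F$ as a dense subring of $F_\R$. Every finitely generated
subgroup of $F$ is discrete in $F_\R$, and every non-zero fractional
ideal is a lattice. By a \emph{splitting} $F_\R=X\times Y$ we mean a
decomposition given by a partition of the places into non-empty sets,
and similarly for three factors. The components of $z\in F_\R$ are
denoted by $z_X$ and $z_Y$, and $B_X(R)$ is the open ball of radius $R$
about the origin of $X$.

The following fact is familiar from the theory of cut and project sets.

\begin{lemma}\label{lem:lattice}
Let $F_\R=X\times Y$ be a splitting, let $L$ be a non-zero fractional
ideal, and let $B\subset Y$ have non-empty interior. Then
$F_\R=L+(B_X(R)\times B)$ for some $R$.
\end{lemma}

\begin{proof}
A character of $F_\R$ which is trivial on $L$ has the form
$z\mapsto\exp(2\pi\sqrt{-1}\operatorname{Tr}(\xi z))$ with $\xi\in F$.
If it is also trivial on $X$ then $\xi_X=0$, and so $\xi=0$. Hence
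$L+X$ is dense, that is, $L$ projects densely into $Y$. The open sets
$L+(B_X(R)\times\interior B)$ therefore increase to $F_\R$ as
$R\to\infty$. The lemma follows since $F_\R/L$ is compact.
\end{proof}

Now let $\sigma$ be an automorphism of $F$ whose square is the
identity. It will be the identity itself except when we treat
reflections. It extends to an automorphism of $F_\R$ which permutes the
places. Let
\[
F_\R=\A\times U\times V
\]
be a splitting into $\sigma$-invariant factors, and let $\Lambda$ be
the group of maps $z\mapsto\sigma^\beta(rz)$ with $r\in F^\times$ and
$\beta\in\{0,1\}$. We consider affine maps
\[
f_i(z)=A_iz+f_i(0),\qquad A_i\in\Lambda,\quad f_i(0)\in F.
\]
These act on each of the three factors separately, and we use the same
symbols for their actions on the factors. The linear part of $f_w$ is
denoted by $A_w$.

\begin{prop}\label{prop:criterion}
Let $\rho$ be a unit of the ring of integers of $F$ with
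$\sigma(\rho)=\rho$. Suppose that the following hold.
\begin{enumerate}
\item[(a)] Each $f_i$ is a contraction of $\A$.
\item[(b)] The coordinates of $\rho$ in $\A\times U$ have modulus less
  than one, and those in $V$ have modulus greater than one.
\item[(c)] There are $\nu\in\N$, a finite set $\Delta_0\subset\Lambda$,
  a set $B\subset V$ with non-empty interior and a bounded set
  $B'\subset V$, such that for every $z\in B$ some $\omega\in\D^\N$
  satisfies, for all $k\geq0$,
  \[
  f_{\omega_k}\circ\cdots\circ f_{\omega_1}(z)\in B',\qquad
  A_{\omega_k}\cdots A_{\omega_1}\in\rho^{\lfloor k/\nu\rfloor}\Delta_0.
  \]
\end{enumerate}
Then the system $(f_i)_{i\in\D}$ on $\A$ has the covering property.
\end{prop}

The second step of the proof adapts the usual way of finding interior
points in integral self-affine tiles \cite{bandt} and in Rauzy fractals
\cite{sirventwang}. For a recent use of overlapping Galois conjugate
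systems, in the construction of model sets, see \cite{bandtmeyer}. The
additional factor $U$ is used in the third step, to make the interior
stable.

\begin{proof}
\emph{Step 1: regular words.} Multiplication by $\rho$ is central in
$\Lambda$. Put $\Delta=\{1,\rho\}\Delta_0\Delta_0^{-1}$. We call a
finite or infinite word $w$ \emph{regular} if
$A_{w|j}\in\rho^{\lfloor j/\nu\rfloor}\Delta$ for each of its initial
segments $w|j$. If $\omega$ is as in (c), then the reversed word
$\omega_k\ldots\omega_1$ is regular for every $k$. Indeed,
\[
A_{\omega_k}\cdots A_{\omega_{k-j+1}}
\in\rho^{\lfloor k/\nu\rfloor-\lfloor(k-j)/\nu\rfloor}\Delta_0\Delta_0^{-1},
\]
and the exponent is $\lfloor j/\nu\rfloor$ or $\lfloor j/\nu\rfloor+1$.

Let $L$ be the fractional ideal generated by $1$ and the elements
$Af_i(0)$ with $A\in\Delta$ and $i\in\D$. Since $\rho$ is a unit,
$\rho L=L$. Thus for every finite regular word $w$,
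\begin{equation}\label{eq:sum}
f_w(0)=\sum_{j=1}^{|w|}A_{w|(j-1)}f_{w_j}(0)\in L.
\end{equation}
Put $E=\A\times U$. By (b), the $E$-component of the $j$-th term in
\eqref{eq:sum} decays exponentially in $j$, uniformly in $w$. Hence the
points $f_w(0)_E$ form a bounded set, and
\[
\Pi(\omega)=\lim_{j\to\infty}f_{\omega|j}(0)_E
\]
defines a continuous map on the compact set of infinite regular words.
Let $T\subset E$ be its image.

\emph{Step 2: $T$ has non-empty interior.} Let $y\in E$ with
$\|y\|\leq1$, and let $k\in\N$. By Lemma \ref{lem:lattice}, applied to
$-B$, there is $z\in L$ with
\[
z_V\in B,\qquad\|z_E+\rho_E^{-k}y\|<R,
\]
where $R$ does not depend on $y$ or $k$. Applying (c) to $z_V$ and
reversing, we obtain a regular word $w$ of length $k\nu$ with
$f_w(z)_V\in B'$. Write $A_w=\rho^kA$ with $A\in\Delta$. Then
\[
f_w(z)=f_w(0)+A(\rho^kz)
\]
belongs to $L+\sum_{A'\in\Delta}A'L$, which is a finitely generated
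subgroup of $F$. Moreover
\begin{equation}\label{eq:approx}
f_w(z)_E=f_w(0)_E-Ay+O(\|\rho_E\|^k).
\end{equation}
So $f_w(z)$ is bounded at every archimedean place, and it lies in a
finite set $Z$ which does not depend on $y$ or $k$.

Now let $k\to\infty$ along a subsequence on which $A$ and
$f_w(z)=\xi\in Z$ are constant, and on which the words $w$ converge
letter by letter to a regular sequence $\omega$. By \eqref{eq:approx},
$Ay=\Pi(\omega)-\xi_E$. The unit ball of $E$ is therefore covered by
the finitely many compact sets $A^{-1}(T-\xi_E)$, with $A\in\Delta$ and
$\xi\in Z$. One of them has non-empty interior, and hence so does $T$.

\emph{Step 3: dense backward orbits.} Choose open balls $O\subset\A$
and $O'\subset U$ with $O\times O'\subset T$. Fix $x\in O$, and let
$\Omega\subset\A$ be the closure of the set of points $f_w^{-1}(x)$,
where $w$ runs over all non-empty words. We claim that $\Omega=\A$.

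Let $K\subset\A$ be the attractor. Given $y\in O'$, write
$(x,y)=\Pi(\omega)$ with $\omega$ regular. For $k\in\N$ put
$w=\omega|k\nu$ and $A_w=\rho^kA$, where $A\in\Delta$, and consider the
point
\[
\xi=\rho^{-k}\bigl((x,y,0)-f_w(0)\bigr)\in F_\R.
\]
We have $\xi_\A=Af_w^{-1}(x)\in A(\Omega\cap K)$, since $f_w^{-1}(x)$
is the point of $K$ coded by a shift of $\omega$. The other components
are
\begin{align*}
\xi_U&=\sum_{j>k\nu}\bigl(\rho^{-k}A_{\omega|(j-1)}f_{\omega_j}(0)\bigr)_U,\\
\xi_V&=-\sum_{j\leq k\nu}\bigl(\rho^{-k}A_{\omega|(j-1)}f_{\omega_j}(0)\bigr)_V.
\end{align*}
By regularity and (b), both sums are dominated by convergent geometric
series which do not depend on $y$ or $k$. Hence there is a closed ball
$B''\subset U\times V$ such that $\xi$ always belongs to the compact set
\[
\Gamma=\Bigl(\bigcup_{A\in\Delta}A(\Omega\cap K)\Bigr)\times B''.
\]
Since $\rho^{-k}f_w(0)\in L$, we have shown that
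\[
\rho^{-k}\bigl(\{x\}\times O'\times\{0\}\bigr)\subset L+\Gamma
\qquad\text{for all }k\in\N.
\]
By (b), it follows that $L+\Gamma$ contains a translate of
$\{0\}\times B_U(R)\times\{0\}$ for every $R$. We apply Lemma
\ref{lem:lattice} with $X=U$ and with arbitrarily small balls in
$Y=\A\times V$, and conclude that $L+\Gamma$ is dense in $F_\R$. It is
also closed, so $L+\Gamma=F_\R$. By Baire's theorem $\Gamma$ has
non-empty interior, and therefore $\Omega\cap K$ has an interior point
$x_0$.

Let $C'\subset\A$ be any bounded set. If $u$ is a sufficiently long
initial segment of a coding of $x_0$, then $f_u(C')\subset\Omega$. By
the definition of $\Omega$ we have $f_u^{-1}(\Omega)\subset\Omega$, so
$C'\subset\Omega$. This proves the claim.

Finally, let $C\subset O$ be a closed ball. By the claim, every
$x\in C$ belongs to $f_w(\interior C)$ for some non-empty word $w$, and
by compactness finitely many words suffice.
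\end{proof}

\section{Proof of Theorem \ref{thm:algebra}}\label{sec:algebra}

For an $m$-tuple $r$ in an abelian group and $n\in\Z^m$ we write
$r^n=\prod_ir_i^{n_i}$. When the linear parts commute, the linear part
of $f_w$ is $r^{\tau(w)}$. This is often used to pass to homogeneous
subsystems, as in \cite{peresshmerkin,fengfeng}. Here it means that
only one monomial $r^n$ has to be a unit. The next lemma shows that
this can be arranged by an arbitrarily small perturbation. For
$n\in\N^m$ we put $\|n\|_1=\sum_in_i$.

\begin{lemma}\label{lem:units}
Let $F_\R=G\times U$ be a splitting, and suppose that the units of $F$
realise every combination of signs at the real places of $G$. Let
$s\in(G^\times)^m$ and let $p$ be a positive probability vector with
\[
\sum_ip_i\log N(s_i)>0.
\]
Then there are $r\in(F^\times)^m$ and $n\in\N^m$, with $(r_i)_G$
arbitrarily close to $s_i$ and $n/\|n\|_1$ arbitrarily close to $p$,
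such that $r^n$ is a unit and $\|(r^n)_U\|<1$.
\end{lemma}

\begin{proof}
Let $n$ run through a sequence of vectors in $\N^m$ with greatest
common divisor one, such that $\|n\|_1\to\infty$ and $n/\|n\|_1\to p$.
For instance, let $n_0$ be a large prime and
$n_i=\lfloor n_0p_i/p_0\rfloor$, adding one to $n_1$ if it is divisible
by $n_0$. Then $N(s^n)\to\infty$. Let $y\in F_\R$ be the element with
$y_G=s^n$ and $N(y)=1$ whose coordinates in $U$ are all equal and
positive. We have $y_U\to0$.

By Dirichlet's unit theorem there is a unit $\rho$ such that all
coordinates of $\rho/y$ have modulus between $1/C$ and $C$, where $C$
depends only on $F$. After multiplying $\rho$ by one of finitely many
fixed units and increasing $C$, we may assume that $\rho/y$ is positive
at the real places of $G$. Thus
\[
\rho_G=s^n\exp(x)
\]
for some $x\in G$ which is bounded independently of $n$, and
$\rho_U\to0$. Put $s_i'=s_i\exp(x/\|n\|_1)$. Then $(s')^n=\rho_G$ and
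$s'\to s$. Fix $n$ so far along the sequence that $\|\rho_U\|<1$ and
that $s'$ and $n/\|n\|_1$ are as close to $s$ and $p$ as we wish.

Extend $n$ to a basis $n^{(1)}=n,n^{(2)},\ldots,n^{(m)}$ of $\Z^m$. The
map
\[
\alpha(r)=\bigl(r^{n^{(1)}},\ldots,r^{n^{(m)}}\bigr)
\]
has an inverse which is also given by monomials. It is therefore a
bijection of $(F^\times)^m$ and a homeomorphism of $(G^\times)^m$, and
it commutes with taking $G$-components. The first entry of $\alpha(s')$
is $\rho_G$. Since $F$ is dense in $F_\R$, we can choose
$\rho_2,\ldots,\rho_m\in F^\times$ whose $G$-components are arbitrarily
close to the remaining entries. Then
$r=\alpha^{-1}(\rho,\rho_2,\ldots,\rho_m)$ satisfies $r^n=\rho$, and
its $G$-components are arbitrarily close to $s'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:algebra}]
Let $(\hat r,\hat t)$ be a point of the parameter set. Put
\begin{equation}\label{eq:p}
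p_i=\frac{N(\hat r_i)}{\sum_jN(\hat r_j)},\qquad
\chi=-\sum_ip_i\log N(\hat r_i).
\end{equation}
Then $\chi>0$ and $H(p)-\chi=\log\sum_jN(\hat r_j)>0$. Let $W=\C^c$,
$\theta$, $g_i$, $B$, $\ell$, $\varepsilon$ and $R$ be given by
Proposition \ref{prop:model}.

We first choose the field. Take distinct primes $q_1,\ldots,q_a$
congruent to $1$ modulo $4$ and an odd integer $Q\geq2(b+c)+1$, and let
\[
F=\Q\bigl(\sqrt{q_1},\ldots,\sqrt{q_a},2^{1/Q}\bigr)\subset\R.
\]
This field has $2^a$ real places and $2^a(Q-1)/2$ complex places. We
identify the $j$-th real coordinate of $\A$ with the embedding which
changes the sign of $\sqrt{q_j}$ and fixes the other generators. By a
classical theorem of Legendre, $x^2-q_jy^2=-1$ has a solution in
positive integers. The unit $x+y\sqrt{q_j}$ is negative at the $j$-th
of these places and positive at the others, so units realise all signs
there. We assign $b$ complex places to $\A$, and $c$ further complex
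places to $V=W$. The remaining places form $U$. They include the
inclusion $F\subset\R$, so $F_\R=\A\times U\times V$ is a splitting.

Let $G=\A\times V$ and $s_i=(\hat r_i,\theta^{-1})$. Since
\[
\sum_ip_i\log N(s_i)=-\chi-\log N(\theta)>0,
\]
Lemma \ref{lem:units} provides $r$ and $n$. Put $\nu=\|n\|_1$,
$p'=n/\nu$ and $\rho=r^n$. Choose $t_i\in F$ with $(t_i)_G$ close to
$(\hat t_i,-i\theta^{-1})$, and let $f_i(z)=r_iz+t_i$. On $\A$ this
system is as close to the given one as we wish, and on $V$ the map
$f_i$ is as close to $g_i^{-1}$ as we wish. We may therefore assume
that $|p'-p|\leq\varepsilon$, that $\|(r_i)_\A\|<1$ and
$\|(r_i^{-1})_V\|<1$, and that
\begin{equation}\label{eq:close}
\|f_{w_\ell}\circ\cdots\circ f_{w_1}(z)-g_w^{-1}(z)\|\leq\varepsilon
\qquad(z\in B,\ w\in\D^\ell).
\end{equation}

We apply Proposition \ref{prop:criterion} with $\sigma$ the identity.
Conditions (a) and (b) hold by construction. To verify (c), take
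$z\in B$ and construct $\omega$ in blocks of length $\ell$. Suppose
that $k$ is a multiple of $\ell$, and that $\omega|k$ has been chosen
with
\[
f_{\omega_k}\circ\cdots\circ f_{\omega_1}(z)\in B,\qquad
|\tau(\omega|k)-kp'|\leq R.
\]
This holds for $k=0$. Apply Proposition \ref{prop:model} to this point
of $B$ and to $\delta=\tau(\omega|k)-kp'$, and append the resulting
word. By \eqref{eq:close}, both conditions then hold at time $k+\ell$.

It follows that the whole orbit of $z$ stays in a bounded set, and that
the integer vectors $\tau(\omega|k)-\lfloor k/\nu\rfloor n$, for
$k\geq0$, stay in a finite set. Neither set depends on $z$. Since
$A_{\omega_k}\cdots A_{\omega_1}$ is multiplication by
\[
r^{\tau(\omega|k)}=\rho^{\lfloor k/\nu\rfloor}\,
r^{\tau(\omega|k)-\lfloor k/\nu\rfloor n},
\]
condition (c) holds. Hence the system $(f_i)$ on $\A$ has the covering
property.
\end{proof}

\section{Reflections and commuting pairs}\label{sec:reflections}

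A similarity which reverses orientation involves complex conjugation,
and the corresponding automorphism of the number field exchanges some
of the other places. We shall accordingly use two copies of the model,
each with its own supply of letters. This is similar to the
representation of a Markov chain by stacks of instructions, as in
\cite{diaconisfulton}.

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Write $\sigma$ for complex conjugation. A system of planar similarities
has the form
\[
z\mapsto\sigma^{\beta_i}(\hat r_iz+\hat t_i),\qquad\beta_i\in\{0,1\},
\]
and its similarity dimension exceeds two exactly when
$\sum_i|\hat r_i|^2>1$. If all $\beta_i$ vanish, we apply Theorem
\ref{thm:algebra} with $\A=\C$. Suppose then that some letter is
\emph{reversing}, by which we mean that $\beta_i=1$. Define $p$ and
$\chi$ by \eqref{eq:p}, and take $W=\C^c$, $\theta$, $g_i$, $B$,
$\ell$, $\varepsilon$ and $R$ from Proposition \ref{prop:model}.

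Let $F_0=\Q(2^{1/Q})$, where $Q=2c+3$, and let $F=F_0(\sqrt{-1})$.
Complex conjugation restricts to the non-trivial automorphism $\sigma$
of $F$ over $F_0$. The real place of $F_0$ gives a factor $\A=\C$ of
$F_\R$, on which $\sigma$ acts by conjugation. Each of the $c+1$
complex places of $F_0$ gives a factor $\C\times\C$, whose coordinates
are the two extensions to $F$ of one embedding of $F_0$. On such a
factor $\sigma$ exchanges the coordinates. We let one of these factors
be $U$, and write the product of the other $c$ as
\[
V=W\times W,\qquad\sigma(z_1,z_2)=(z_2,z_1).
\]

There are no real places, so Lemma \ref{lem:units} applies to
$G=\A\times V$ and $s_i=(\hat r_i,\theta^{-1},1)$. We obtain $r$ and
$n$, and put $p'=n/\|n\|_1$. We may assume $|p'-p|\leq\varepsilon$.
Choose $t_i\in F$ with $(t_i)_G$ close to $(\hat t_i,-i\theta^{-1},0)$,
and set
\[
f_i(z)=\sigma^{\beta_i}(r_iz+t_i),\qquad
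\rho=r^n\sigma(r^n),\qquad\nu=2\|n\|_1.
\]
On $\A$ this system is close to the given one. The unit $\rho$ is fixed
by $\sigma$, and $r_i\sigma(r_i)$ is close to
$(\theta^{-1},\theta^{-1})$ on $V$. Hence conditions (a) and (b) of
Proposition \ref{prop:criterion} hold when the approximation is good
enough. It remains to verify (c), which we do for the set $B\times B$.

On $V$ we have
\[
f_i(z_1,z_2)=\sigma^{\beta_i}\bigl(\varphi_i(z_1),\psi_i(z_2)\bigr),
\]
where $\varphi_i$ and $\psi_i$ are affine maps of $W$, as close as we
wish to $g_i^{-1}$ and to the identity respectively. We regard a point
of $V$ as a pair of particles in $W$, and call the one in the first
coordinate \emph{active}. Thus $f_i$ moves the active particle by
$\varphi_i$ and the other by $\psi_i$, after which the particles
exchange roles if $i$ is reversing.

Starting from a point of $B\times B$, we construct $\omega$ as follows.
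Each particle holds a word. At each step the active particle spends the
first unused letter of its word, and this becomes the next letter of
$\omega$. A particle receives a new word at time zero, and again as
soon as it has used up the previous one. The new word is given by
Proposition \ref{prop:model}, applied to the current position of the
particle and to $\delta=\tau(u)-|u|p'$, where $u$ consists of all the
letters this particle has spent.

We have $|\delta|\leq R$ at these times by induction, and we must check
that the particle then lies in $B$. Each word contains a reversing
letter, so no particle is active for more than $2\ell$ consecutive
steps. Hence, between receiving a word $w$ and using it up, a particle
is moved by $\varphi_{w_1},\ldots,\varphi_{w_\ell}$ in this order, with
at most $2\ell^2$ of the maps $\psi_i$ inserted. There are finitely
many compositions of this kind. If the approximation is good enough,
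each of them is within $\varepsilon$ of $g_w^{-1}$ on $B$. By
Proposition \ref{prop:model} (2), the particle returns to $B$. So the
construction continues indefinitely, and both particles stay in a
bounded set which does not depend on the starting point.

After $k$ steps, let $u'$ be the word spent by the particle which was
active at time zero, and $u''$ the word spent by the other. Then
\[
\tau(u')=|u'|p'+O(1),\qquad\tau(u'')=|u''|p'+O(1).
\]
Here and below the constants do not depend on $k$ or on the starting
point. The particles spend reversing letters alternately, so the
numbers of reversing letters in $u'$ and $u''$ differ by at most one.
Since $p'$ is positive, it follows that $|u'|$ and $|u''|$ are both
$k/2+O(1)$. Hence
\begin{equation}\label{eq:types}
\tau(u')=\lfloor k/\nu\rfloor n+O(1),\qquad
\tau(u'')=\lfloor k/\nu\rfloor n+O(1).
\end{equation}
Put $e_j=\beta_{\omega_1}+\cdots+\beta_{\omega_j}$. The letter
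$\omega_j$ belongs to $u'$ exactly when $e_{j-1}$ is even. Induction on
$k$ gives
\[
A_{\omega_k}\cdots A_{\omega_1}z
=\sigma^{e_k}\Bigl(z\prod_{j=1}^k\sigma^{e_{j-1}}(r_{\omega_j})\Bigr)
=\sigma^{e_k}\Bigl(r^{\tau(u')}\,\sigma\bigl(r^{\tau(u'')}\bigr)\,z\Bigr).
\]
By \eqref{eq:types}, this map lies in
$\rho^{\lfloor k/\nu\rfloor}\Delta_0$ for a fixed finite set
$\Delta_0\subset\Lambda$. Thus (c) holds, and Proposition
\ref{prop:criterion} gives the covering property on $\A=\C$.
\end{proof}

Our last proof uses the fact that commuting pairs of matrices can be
approximated by simultaneously diagonalisable pairs. This is due to
Motzkin and Taussky \cite{motzkintaussky}. We include Guralnick's
argument \cite{guralnick}, since we need the statement over $\R$.

\begin{proof}[Proof of Corollary \ref{cor:pairs}]
Decompose $\R^d$ into cyclic subspaces for $A_0$. On each of them add a
real multiple of the identity to $A_0$, in such a way that the
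resulting blocks have disjoint spectra. This gives a cyclic matrix $S$
which commutes with $A_0$. Failure to be cyclic is an algebraic
condition which is invariant under scaling, so $A_1'=A_1+\eta S$ is
cyclic for all but finitely many $\eta$. Take such an $\eta$ close to
zero. Since $A_0$ commutes with $A_1'$, we have $A_0=P(A_1')$ for a
real polynomial $P$.

Now choose a real matrix $A_1''$ with simple spectrum close to $A_1'$,
and put $A_0''=P(A_1'')$. The pair $(A_0'',A_1'')$ is arbitrarily close
to $(A_0,A_1)$. After a linear change of coordinates, both of its
matrices act by multiplication on some $\R^a\times\C^b$, and all their
eigenvalues are non-zero and of modulus less than one. Theorem
\ref{thm:algebra} gives a further arbitrarily small perturbation, still
with commuting linear parts, which has the covering property.
\end{proof}

\end{document}
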